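\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\def\bC{\mathbb C}
\def\bR{\mathbb R}
\def\bZ{\mathbb Z}
\def\cA{\mathcal A}
\def\cB{\mathcal B}
\def\cG{\mathcal G}
\def\cL{\mathcal L}
\def\cR{\mathcal R}
\def\cT{\mathcal T}
\def\fg{\mathfrak g}
\def\ft{\mathfrak t}
\def\eps{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title[Laplace eigenfunctions on compact simple Lie groups]
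{Sharp $L^p$ bounds for Laplace eigenfunctions\\ on any compact simple Lie group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $p\geq2$, we determine the growth exponent of the $L^p$ norms of Laplace eigenfunctions on a compact simple Lie group of dimension $d$ and rank $r\geq2$. The critical value of $p$ is $2(d+r)/(d+r-4)$. For class functions it is $2d/(d-2)$, as conjectured by Y.~Zhang. The results do not depend on the discrete restriction conjecture for the maximal torus. The proof combines a transference theorem for $L^{p'}\to L^p$ multipliers with decoupling and a count of lattice points.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

On a compact Lie group $G$, representation theory attaches a global symbol to an operator. The resulting calculi $\Psi^m_{\rho,\delta}(G)$ were proposed by Ruzhansky and Turunen \cite{RT} and developed intrinsically by Fischer \cite{Fi}. Her analysis rests on the functions of the positive Laplace--Beltrami operator $\cL$. Smooth spectral cut-offs belong uniformly to $\Psi^0_{1,0}$, and this leads to kernel estimates and to an $L^p$ theory. A bounded function of $\cL$ with no regularity belongs in general only to the extreme class $\Psi^0_{0,0}$, where symbol estimates say much less.\footnote{One statement in the arXiv version of \cite{Fi} gives type $(1,0)$ without assuming regularity. The sequence $(-1)^k$ on the circle shows that some is needed. Our proofs do not use the results of \cite{Fi}.} All such operators are built from the projectors onto the eigenspaces of $\cL$. Our aim is to find the $L^2\to L^p$ norms of these projectors, in other words the best exponent $\gamma$ in
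\begin{equation}\label{eq_problem}
\|f\|_{L^p(G)}\leq C\lambda^{\gamma}\|f\|_{L^2(G)},\qquad \cL f=\lambda^2f,\quad \lambda\geq1 .
\end{equation}

This is a classical problem on any closed manifold. Sogge's universal bounds \cite{So} are attained on spheres, and they settle it for $SU(2)$ and $SO(3)$. On the torus $\mathbb T^r$, $r\geq3$, the expected answer is Bourgain's discrete restriction conjecture \cite{Bo}, with critical value $p=2r/(r-2)$. The decoupling theorem of Bourgain and Demeter \cite{BD} reaches $p=2(r+1)/(r-1)$; see \cite{Pe} for recent progress when $p$ is large.

On symmetric spaces of higher rank, Sarnak \cite{Sa} and Marshall \cite{Ma} bounded the \emph{joint} eigenfunctions of the invariant differential operators; see also \cite{HHH}. An eigenspace of $\cL$ on a group of rank $r$ may however be the sum of about $\lambda^{r-2}$ joint eigenspaces. Thus \eqref{eq_problem} involves both the focusing found on spheres and the arithmetic found on tori.

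The best previous results known to us are due to Y.~Zhang \cite{Z2}. For a simple group of dimension $d$, put $s=2d/(d-r)$. He proved \eqref{eq_problem} with $\gamma=\frac{d-2}2-\frac dp$ when $r\geq5$ and $p>\frac{2sr}{sr-4s+4}$, and with an $\eps$-loss when $r\geq4$ and $p>\frac{2s(r+1)}{sr-3s+4}$. We obtain the exponent for every $p$ and in every rank $r\geq2$.

\begin{theorem}\label{thm_main}
Let $G$ be a connected compact Lie group with simple Lie algebra, of dimension $d$ and rank $r\geq2$, with a bi-invariant metric. Set
$$
p_c=\frac{2(d+r)}{d+r-4},\qquad
\gamma(p)=\begin{cases}
\frac{d-r}2\big(\frac12-\frac1p\big)&\text{if }2\leq p\leq p_c,\\[1mm]
\frac{d-2}2-\frac dp&\text{if }p_c\leq p\leq\infty .
\end{cases}
$$
\begin{enumerate}
\item The estimate \eqref{eq_problem} holds for every $\gamma>\gamma(p)$.
\item It fails for every $\gamma<\gamma(p)$.
\item If $r\geq5$ and $p>p_c$, it holds with $\gamma=\gamma(p)$.
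\end{enumerate}
\end{theorem}

For example, on $SU(6)$ the two ranges of \cite{Z2} are $p>70/19$ and $p>42/13$, whereas $p_c=20/9$. To our knowledge, the exponent was not known for all $p$ on any irreducible symmetric space of rank at least two.

Zhang also conjectured a larger range for class functions, and showed that it would follow from Bourgain's conjecture \cite{Z2}. We prove it for simple groups without that assumption.

\begin{theorem}\label{thm_class}
Let $G$ be as above, and consider \eqref{eq_problem} for class functions $f$ only. Then the three assertions of Theorem \ref{thm_main} hold with $p_c$ replaced by $\frac{2d}{d-2}$ and $\gamma(p)$ replaced by $\max\big(0,\frac{d-2}2-\frac dp\big)$.
\end{theorem}

Let us describe the method. The projector is the image of an exponential sum $k$ on a maximal torus under a linear map $k\mapsto\cT_k$. As in \cite{Ma,Z2}, we decompose according to the distance from each wall. The Stein--Tomas interpolation argument then suffices in rank two. In higher rank it loses a power of $\lambda$, and we need two further ingredients.

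The first is a transference theorem (Theorem \ref{thm_transfer}), which bounds the $L^{p'}\to L^p$ norm of $\cT_k$ by that of convolution with $k$. Transference of central $L^p\to L^p$ multipliers goes back to Coifman and Weiss \cite{CW}, but here the dispersion across the torus has to be captured too. We do this by evaluating functions at points of the complexified group. The construction borrows from Lassalle's formula \cite{La}, from Hall's coherent states \cite{Ha}, and from the description of Gaussian beams by complex source points \cite{De}. The imaginary part of our source point is adapted to the distance from the walls. No regularity of the highest weights is assumed.

Transference makes decoupling available on $G$, but decoupling stops short of the conjectured exponent on the torus. The second ingredient (Proposition \ref{prop_count}) makes up the difference by counting lattice points in anisotropic caps. It relies on slicing and the geometry of numbers; for related counts see \cite{BR,GM,ZZ}. The simplicity of $G$ is essential in this step, and we make no claim about products of groups.

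After the preliminaries of Section \ref{sec_prelim}, we state the two ingredients in Section \ref{sec_local} and deduce Parts (1) and (2) of both theorems in Section \ref{sec_proofs}. Sections \ref{sec_transfer} and \ref{sec_count} contain the proofs of the two ingredients. Part (3) is proved in Appendix \ref{sec_eps}.

\medskip
\noindent\textbf{Notation:} $N$ is a large parameter. We write $A\lesssim B$ for $A\leq CB$, where $C$ may depend on $G$, on the exponents and on fixed cut-offs. We write $A\approx B$ for $A\lesssim B\lesssim A$, and $A\lessapprox B$ when $A\leq C_\eps N^\eps B$ for all $\eps>0$. Haar measures have mass one. The $L^{p'}\to L^p$ norm of an operator is denoted by $\|\cdot\|_{[p]}$. Its logarithm is convex in $1/p$, and $\|E\|_{[p]}=\|E\|_{L^2\to L^p}^2$ for an orthogonal projector $E$. For a function $k$ on a torus, $\|k\|_{[p]}$ refers to convolution with $k$.

\section{Preliminaries}\label{sec_prelim}

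Here we fix the notation for the group and collect the facts needed about its maximal torus. Eigenfunctions lift to the universal cover, so we assume that $G$ is simply connected, except in Section \ref{subsec_sharp}.

\subsection{Roots and characters}
Let $T=\exp\ft$ be a maximal torus, with Weyl group $W$, and identify $\ft$ with its dual. There are $n$ positive roots, where $d=2n+r$. We denote the simple roots by $\alpha_j$, the fundamental weights by $\omega_j$, and the half-sums of the positive roots and coroots by $\rho$ and $\rho^\vee$. The element $\exp H$ acts on a vector of weight $\mu$ by $e^{i\ip\mu H}$.

We use the coordinates $\mu_j=\ip\mu{\alpha_j^\vee}$ for frequencies and $H_j=\ip{\omega_j}H$ for positions. The weight lattice is then $P=\bZ^r$, and $T=(\bR/2\pi\bZ)^r$. The distance to $0$ in $T$ or in $\bR/2\pi\bZ$ is written $\|\cdot\|$. Since $\fg$ is simple, we may rescale the metric so that $\ip\cdot\cdot$ is integer-valued on $P$.

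For $\mu\in P$ set
$$
D(\mu)=\prod_{\alpha>0}\frac{\ip\mu{\alpha^\vee}}{\ip\rho{\alpha^\vee}},\qquad
\delta(H)=\prod_{\alpha>0}2i\sin\frac{\ip\alpha H}2,\qquad
\chi_\mu(\exp H)=\sum_{w\in W}\frac{\sgn(w)e^{i\ip\mu{wH}}}{\delta(H)} .
$$
For $\mu$ in the set $P_+$ of strictly dominant weights, $D(\mu)$ and $\chi_\mu$ are the dimension and the character of the representation of highest weight $\mu-\rho$. Let $\Pi_\mu$ be convolution with $D(\mu)\chi_\mu$. It is an orthogonal projector, it vanishes for singular $\mu$, and $\Pi_{w\mu}=\Pi_\mu$. On its range, $\cL=|\mu|^2-|\rho|^2$. Given an eigenvalue $\lambda^2$, we put
$$
N^2=\lambda^2+|\rho|^2,\qquad S=\{\mu\in P:|\mu|=N\},\qquad E_N=\frac1{|W|}\sum_{\mu\in S}\Pi_\mu .
$$
Thus $E_N$ is the projector onto the eigenspace.

\subsection{Central multipliers}
For a finitely supported function $a$ on $P$, let $\Op(a)=\sum_{\mu\in P}a(\mu)\Pi_\mu$. It acts on the range of $\Pi_\mu$ by the scalar $\sum_wa(w\mu)$. Its convolution kernel $K_a$ extends to a holomorphic class function on the complexification $G_\bC$, and for $H\in\ft_\bC$
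\begin{equation}\label{eq_kernel}
\delta(H)K_a(\exp H)=\sum_{w\in W}\sgn(w)\,\check a(wH),\qquad
\check a(H):=\sum_{\mu\in P}a(\mu)D(\mu)e^{i\ip\mu H}.
\end{equation}
To divide by $\delta$ we use the $W$-invariant function
$$
\delta_N(H)=\prod_{\alpha>0}\Big(\Big|\sin\frac{\ip\alpha{\re H}}2\Big|+\frac1N\Big).
$$

\begin{lemma}\label{lem_division}
If $F$ is entire on $\ft_\bC$, then $\delta_N(H)|F(H)|\lesssim\sup_{|H'-H|\leq1/N}|\delta(H')F(H')|$.
\end{lemma}

\begin{proof}
Consider the line $H'=H+z\rho/|\rho|$, $z\in\bC$. Each factor of $\delta(H')$ has boundedly many zeros in $|z|\leq1$. Hence some circle centred at $0$, of radius in $[\frac1{2N},\frac1N]$, stays at distance $\gtrsim1/N$ from all the zeros. On this circle, $|\sin(\ip\alpha{H'}/2)|$ is $\gtrsim1/N$, and it is also at least $|\sin(\ip\alpha{\re H}/2)|-C/N$. So $|\delta(H')|\gtrsim\delta_N(H)$ there, and the maximum principle concludes.
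\end{proof}

\subsection{Lattice points on a sphere}
For $Z\subset S$, let $k_Z(\theta)=\sum_{\mu\in Z}e^{i\ip\mu\theta}$. We use the following consequence of decoupling. It is \cite[Theorem 2.2]{BD} for the subset $S/N$ of the unit sphere, with the radius of the ball of integration tending to infinity.

\begin{theorem}[Bourgain--Demeter]\label{thm_BD}
Let $p_1=2(r+1)/(r-1)$. Every function $F$ on $T$ with spectrum in $S$ satisfies $\|F\|_{L^{p_1}}\lessapprox\|F\|_{L^2}$. Consequently $\|k_Z\|_{[p_1]}\lessapprox1$ for every $Z\subset S$.
\end{theorem}

The next fact is classical.

\begin{lemma}\label{lem_plane}
Any two-dimensional affine plane contains $\lessapprox1$ points of $S$, uniformly in the plane. In particular $\#S\lessapprox N^{r-2}$.
\end{lemma}

\begin{proof}
We may assume that the plane contains three points of $S$. Orthogonalising their differences gives orthogonal vectors $v,v'\in P$ of length $\lesssim N^3$ which span its direction. A point $\mu\in S$ of the plane is determined by the integers $X=|v'|^2\ip\mu v$ and $X'=\ip\mu{v'}$. They satisfy $X^2+|v|^2|v'|^2X'^2=M$ for a fixed positive integer $M\leq N^C$. By factorisation of ideals in an imaginary quadratic field, the number of solutions is at most six times the number of divisors of $M$.
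\end{proof}

\section{Multipliers localised on the torus}\label{sec_local}

We now define the pieces into which $E_N$ is cut, and state the two results which control them.

\subsection{Scales}

\begin{definition}
A \emph{scale} is a family $s=(s_\alpha)_{\alpha>0}$ of powers of $2$ in $[1/N,1]$. We associate with it
$$
\Omega_s=\Big\{\theta\in T:\ \frac{s_\alpha}4\leq\Big|\sin\frac{\ip\alpha\theta}2\Big|+\frac1N\leq4s_\alpha\ \text{ for all }\alpha>0\Big\},\qquad
\Delta=\prod_{\alpha>0}s_\alpha .
$$
We choose positive roots $\beta_1,\dots,\beta_r$ successively, so that $\beta_j$ minimises $s_\alpha$ among the roots outside the span of $\beta_1,\dots,\beta_{j-1}$. We put $\sigma_j=s_{\beta_j}$, so that $\sigma_1\leq\dots\leq\sigma_r$, and
$$
Q=\frac{\sigma_1\cdots\sigma_r}{\sigma_1^r},\qquad
\cR=\sum_{j=1}^r[-\sigma_j^{-1},\sigma_j^{-1}]\,\beta_j .
$$
The \emph{density} of $Z\subset S$ at the scale $s$ is
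$$
\Lambda(Z)=\sigma_1\cdots\sigma_r\,\max_{\xi\in\ft}\#\big(Z\cap(\xi+\cR)\big).
$$
\end{definition}

There are $O((\log N)^n)$ scales. Fix an even function $\zeta\in C_c^\infty(-2,2)$ with values in $[0,1]$ and equal to $1$ on $[-1,1]$. Put $\zeta_{\alpha,\sigma}(\theta)=\zeta(\sigma^{-1}\sin(\ip\alpha\theta/2))$ and
$$
\varphi_s=\prod_{\alpha>0}(\zeta_{\alpha,s_\alpha}-\zeta_{\alpha,s_\alpha/2}),
$$
where the second term is omitted when $s_\alpha/2<1/N$. Then $\sum_s\varphi_s=1$, $\supp\varphi_s\subset\Omega_s$ and $|\nabla\varphi_s|\lesssim\sigma_1^{-1}$.

Let $\psi(\mu)=\zeta(|\mu|/N)$. For $k\in C^\infty(T)$ we define the operator $\cT_k=\Op(\psi\widehat k)$ on $G$. Then
\begin{equation}\label{eq_decomp}
|W|\,E_N=\cT_{k_S}=\sum_s\cT_{\varphi_sk_S}.
\end{equation}

\subsection{The two main estimates}
Both statements are uniform in the scale $s$.

\begin{theorem}[Transference]\label{thm_transfer}
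If $k\in C^\infty(T)$ is supported in $\Omega_s$ and $2\leq p\leq\infty$, then
$$
\|\cT_k\|_{[p]}\lessapprox\Big(\frac{N^n}\Delta\Big)^{1-2/p}Q^{1/p}\,\|k\|_{[p]} .
$$
\end{theorem}

\begin{proposition}\label{prop_count}
The set $S$ is a disjoint union of $O(\log N)$ sets $Z$, for each of which there is $\kappa\in(0,1]$ such that, with $\Lambda=\Lambda(Z)$,
\begin{gather}
\sigma_1^{-1}+|\ip\mu{\beta_1}|\lesssim\kappa N\quad\text{for all }\mu\in Z,\label{eq_c1}\\
\Lambda^{n/2}\lessapprox\kappa\Delta,\label{eq_c2}\\
\min\Big(Q^{\frac{r-1}4}\Lambda^{\frac{n-1}2},\ \kappa N^{r-2}\Lambda^{\frac{n+r-2}2}\Big)\lessapprox\Delta .\label{eq_c3}
\end{gather}
\end{proposition}

The first term in \eqref{eq_c3} is the one needed to use decoupling, and the second is the one needed to use the kernel bound.

\section{The eigenfunction bounds}\label{sec_proofs}

In this section we assume Theorem \ref{thm_transfer} and Proposition \ref{prop_count}, and prove Parts (1) and (2) of Theorems \ref{thm_main} and \ref{thm_class}.

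\subsection{Estimates at the endpoints}
The function $\widetilde\varphi_s=\prod_j\zeta_{\beta_j,8\sigma_j}$ equals $1$ on $\Omega_s$ and on $\Omega_s-\Omega_s$.

\begin{lemma}\label{lem_endpoints}
Let $Z$ and $\kappa$ be as in Proposition \ref{prop_count}, and let $k=\varphi_sk_Z$. Then
$$
\|\widetilde\varphi_sk_Z\|_{[2]}+\|\cT_k\|_{[2]}\lesssim\Lambda,\qquad
\|\cT_k\|_{[\infty]}\lessapprox\kappa N^{n+r-2}\Delta^{-1}.
$$
\end{lemma}

\begin{proof}
The spectrum of $\widetilde\varphi_s$ consists of points $\sum m_j\beta_j$ with $m\in\bZ^r$, and the coefficients are $\lesssim\prod\sigma_j(1+\sigma_j|m_j|)^{-2}$. Summing over translates of $\cR$ shows that the Fourier coefficients of $\widetilde\varphi_sk_Z$ are $\lesssim\Lambda$. The Fourier coefficients of $\varphi_s$ are bounded in $\ell^1$, and $k=\varphi_s\widetilde\varphi_sk_Z$. This gives the first estimate.

For the second, let $a=\psi\widehat k$. Then $\check a(H)=\int_T\partial_{\beta_1}k(\theta)\Psi(H-\theta)\,d\theta$, where
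$$
\Psi(H)=\sum_\mu\psi(\mu)\frac{D(\mu)}{i\ip\mu{\beta_1}}e^{i\ip\mu H}.
$$
The fraction is a polynomial of degree $n-1$. Hence $|\Psi(H)|\lesssim_MN^{n-1+r}(1+N\|\re H\|)^{-M}$ for $|\im H|\leq1/N$ and every $M$. For $\theta\in\Omega_s$ we have
$$
\Delta\lesssim\delta_N(\theta)\lesssim\delta_N(H)(1+N\|\re H-\theta\|)^n .
$$
Therefore $|\check a(H)|\lesssim N^{n-1}\Delta^{-1}\delta_N(H)\|\partial_{\beta_1}k\|_\infty$. By \eqref{eq_c1} and Lemma \ref{lem_plane}, $\|\partial_{\beta_1}k\|_\infty\lessapprox\kappa N^{r-1}$. Now apply \eqref{eq_kernel} and Lemma \ref{lem_division}.
\end{proof}

\subsection{The upper bounds}

\begin{proof}[Proof of Theorem \ref{thm_main}, Part (1)]
We have $1-2/p_c=2/(n+r)$ and $1-2/p_1=2/(r+1)$. Let $k=\varphi_sk_Z$ as above. Theorems \ref{thm_BD} and \ref{thm_transfer} give
$$
\|\cT_k\|_{[p_1]}^{(r+1)/2}\lessapprox N^n\Delta^{-1}Q^{\frac{r-1}4}.
$$
We interpolate the $L^2$ bound of Lemma \ref{lem_endpoints} either with this estimate or with the bound at $p=\infty$. By \eqref{eq_c3},
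$$
\|\cT_k\|_{[p_c]}^{(n+r)/2}\lessapprox
\frac{N^n}\Delta\min\Big(Q^{\frac{r-1}4}\Lambda^{\frac{n-1}2},\ \kappa N^{r-2}\Lambda^{\frac{n+r-2}2}\Big)\lessapprox N^n .
$$
Summing over $Z$ and $s$ in \eqref{eq_decomp} yields $\|E_N\|_{[p_c]}\lessapprox N^{2n/(n+r)}=N^{2\gamma(p_c)}$. Moreover $\|E_N\|_{[2]}=1$, and by Lemma \ref{lem_plane}
\begin{equation}\label{eq_sup}
\|E_N\|_{[\infty]}=\sum_{\mu\in S\cap P_+}D(\mu)^2\lessapprox N^{d-2}.
\end{equation}
The other values of $p$ follow by interpolation.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_class}, Part (1)]
By \eqref{eq_sup} and H\"older's inequality, it suffices to prove $\|f\|_{L^p}\lessapprox\|f\|_{L^2}$ for $1-2/p=2/d$.

Fix $s$ and $Z$, and let $RF=1_{\Omega_s}\cdot(k_Z*(1_{\Omega_s}F))$. This operator is unchanged when $k_Z$ is replaced by $\widetilde\varphi_sk_Z$, so $\|R\|_{[2]}\lesssim\Lambda$. Also $\|R\|_{[p_1]}\lessapprox1$ and $\|R\|_{[\infty]}\lessapprox N^{r-2}$. Interpolation, \eqref{eq_c2} and \eqref{eq_c3} give
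$$
\|R\|_{[p]}^{d/2}\lessapprox\Lambda^{n/2}\min\Big(\Lambda^{\frac{n-1}2},\ N^{r-2}\Lambda^{\frac{n+r-2}2}\Big)\lessapprox\Delta^2 .
$$
By the $TT^*$ identity and summation over $Z$, every $F$ with spectrum in $S$ satisfies
\begin{equation}\label{eq_localtorus}
\|F\|_{L^p(\Omega_s)}\lessapprox\Delta^{1-2/p}\|F\|_{L^2(T)}.
\end{equation}
Let $F^*(\theta)=\sup_{|H-\theta|\leq1/N}|F(H)|$, with $H$ complex. Taylor's formula gives $F^*\leq\sum_I(C/N)^{|I|}|\partial^IF|/I!$, and $\|\partial^IF\|_{L^2}\leq(CN)^{|I|}\|F\|_{L^2}$. So \eqref{eq_localtorus} also holds with $F^*$ on the left.

If the eigenfunction $f$ is a class function, then $F=\delta\cdot(f\circ\exp)$ has spectrum in $S$ and $\|F\|_{L^2(T)}\approx\|f\|_{L^2(G)}$. By Weyl's integration formula and Lemma \ref{lem_division},
$$
\|f\|_{L^p(G)}^p\lesssim\int_T(F^*)^p\,\delta_N^{2-p}\lesssim\sum_s\Delta^{2-p}\|F^*\|_{L^p(\Omega_s)}^p\lessapprox\|f\|_{L^2(G)}^p .\qedhere
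$$
\end{proof}

\subsection{Sharpness}\label{subsec_sharp}
The examples are the usual ones, cf.\ \cite{Ma,Z2}. Here $G$ need not be simply connected.

The representation of highest weight $2m\rho$ is defined on $G$, since $2\rho$ is in the root lattice. Let $f_m$ be its diagonal coefficient at a unit highest weight vector. Then $\lambda\approx m$, $|f_m|\leq1$ and $f_m^l=f_{lm}$. For a fixed integer $l\geq p/2$, Schur's relations give
$$
\|f_m\|_{L^p}^p\geq\|f_{lm}\|_{L^2}^2\approx m^{-n}\approx\|f_m\|_{L^2}^2 .
$$
Hence \eqref{eq_problem} requires $\gamma\geq n(\frac12-\frac1p)$.

Next, the interval $[m^2,4m^2]$ contains $\approx m^d$ eigenvalues counted with multiplicity, but only $O(m^2)$ distinct ones. One of them has multiplicity $M\gtrsim m^{d-2}$. The kernel $f$ of its projector is a class eigenfunction with $\|f\|_{L^\infty}=M$ and $\|f\|_{L^2}=M^{1/2}$. Bernstein's inequality $\|f\|_{L^\infty}\lesssim m^{d/p}\|f\|_{L^p}$ then forces $\gamma\geq\frac{d-2}2-\frac dp$. As $\gamma\geq0$ is trivially necessary, Part (2) of both theorems is proved.

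\section{Transference}\label{sec_transfer}

This section contains the proof of Theorem \ref{thm_transfer}. We express $\ip{\cT_kf}{f'}$ as an average of convolution forms on $T$, and estimate the average by bilinear interpolation.

Fix a small $\eta>0$, take $N$ large in terms of $\eta$, and set
$$
L=N^\eta,\qquad h=\max(N^{-1},L^{-2}\sigma_1),\qquad Y=h\rho^\vee,\qquad y=\exp(-iY)\in G_\bC .
$$
Then $h\leq\sigma_1$ and $Lh$ is small. The element $y$ acts on a vector of weight $\mu$ by $e^{\ip\mu Y}$. It suffices to prove the theorem with a loss $L^C$, where $C$ depends only on $G$.

\subsection{Frequency cut-offs}
Let $\mu^+$ be the dominant element of $W\mu$. Let $\phi\geq0$ be a smooth radial function on $\ft$, of integral one and supported in $\{|\mu_j|\leq1\ \forall j\}$, and put $\phi_h=h^r\phi(h\,\cdot)$. Let $u$ be the convolution of $\phi_h$ with the indicator function of the dominant chamber. Let $\mu\mapsto\mu^\flat$ be the convolution of $\phi_h$ with $\mu\mapsto\mu^+$. Then
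$$
\sum_wu(w\mu)=1,\qquad(w\mu)^\flat=\mu^\flat,\qquad\supp u\subset U:=\{\mu:\mu_j\geq-1/h\ \ \forall j\}.
$$

\begin{lemma}\label{lem_fold}
On $U$, the derivatives of order $l\geq0$ of $u$ and of $h(\mu^\flat-\mu)$ are $O(h^l)$. Both functions are independent of $\mu_j$ on the part of $U$ where $\mu_j\geq C/h$.
\end{lemma}

\begin{proof}
By scaling we may take $h=1$. The claims for $u$ are clear. The function $\mu^\flat-\mu$ is the convolution of $\phi$ with $\xi^+-\xi$. On the set $\{\xi_l\geq-2\ \forall l\}$ this last function is bounded, because $\xi\mapsto\xi^+$ is Lipschitz and fixes the chamber.

Take $\xi$ in this set, with $\xi_j$ large, and write $\xi^+=w\xi$. Then $\ip\xi{\omega_j-w^{-1}\omega_j}\leq0$. If $w\omega_j\neq\omega_j$, then $\omega_j-w^{-1}\omega_j$ is a sum of simple roots in which $\alpha_j$ occurs, and this scalar product is positive. So $w\omega_j=\omega_j$, and $(\xi+t\omega_j)^+=\xi^++t\omega_j$ for all $t\geq0$.
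\end{proof}

Choose smooth real functions $b_l$, $l\geq0$, with $\sum b_l^2=1$ on $\bR$ and $|b_l^{(m)}|\lesssim_m2^{-lm}$. We take $b_0$ supported in $(-\infty,2]$ and $b_l$ supported in $[2^{l-1},2^{l+1}]$ for $l\geq1$. For $l_1,\dots,l_r\geq0$ put
$$
b(\mu)=\prod_jb_{l_j}(h\mu^\flat_j),\qquad N_j=2^{l_j}/h .
$$
The function $b$ is $W$-invariant. By Lemma \ref{lem_fold}, $|\mu_j|+1/h\approx N_j$ on $\Gamma:=U\cap\supp b$.

We insert $1=\sum_w\sum_bu(w\mu)b(\mu)^2$ in the definition of $\cT_k$. We have $\Op(a\circ w)=\Op(a)$, and replacing $k$ by $k\circ w$ only permutes the $s_\alpha$. Only $O((\log N)^r)$ functions $b$ contribute, all with $N_j\lesssim N$. It is therefore enough to estimate
$$
\cT=\Op(\psi\,u\,b^2\,\widehat k)
$$
for one such $b$, which we now fix. We set
$$
N_\alpha=\max\{N_j:\ip{\omega_j}{\alpha^\vee}\neq0\},\qquad V=\prod_{\alpha>0}(hN_\alpha)^{-1},\qquad\ell_j=(hN_j)^{-1/2}\leq1 .
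$$

We call a smooth function $a$ \emph{tame} if $|\partial^Ia|\lesssim_I\prod_jN_j^{-I_j}$ on $\Gamma$ for every multi-index $I$. By Lemma \ref{lem_fold}, the functions $u$, $h(\mu^\flat-\mu)$, $b$, $\psi$ and $\ip\mu{\alpha^\vee}/N_\alpha$ are tame.

\subsection{The factorisation}
Let $\nu(\mu)=\chi_\mu(y^2)/D(\mu)$. Weyl's denominator identity for the dual root system gives
$$
\nu(\mu)=\prod_{\alpha>0}\frac{\sinh(h\ip\mu{\alpha^\vee})}{\ip\mu{\alpha^\vee}}\cdot\frac{\ip\rho{\alpha^\vee}}{\sinh(h\ip\rho{\alpha^\vee})},
$$
which is a smooth, positive, $W$-invariant function on $\ft$. Up to a constant $\approx1$, $\nu(\mu)e^{-2\ip\mu Y}$ is the product of the numbers $(1-e^{-2z})/z$ with $z=h\ip\mu{\alpha^\vee}$. On $\Gamma$ we have $z\geq-C$ and $1+|z|\approx hN_\alpha$. Hence
\begin{equation}\label{eq_nu}
V^{-1}\nu(\mu)e^{-2\ip\mu Y}\ \text{ is tame and }\approx1\text{ on }\Gamma .
\end{equation}

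If $f,f'$ are finite sums of matrix coefficients, extended holomorphically to $G_\bC$, then
\begin{equation}\label{eq_lassalle}
\iint_{G\times G}f(g_1yg_2)\overline{f'(g_1yg_2)}\,dg_1dg_2=\sum_{\mu\in P_+}\nu(\mu)\ip{\Pi_\mu f}{f'} .
\end{equation}
This is a case of the formula in \cite{La}. To check it, take $f=\tr(A\pi(\cdot))$ with $\pi$ irreducible. Integration in $g_1$ gives $\|\pi(y)\pi(g_2)A\|_{HS}^2/\dim\pi$. Averaging $\pi(g_2)^{-1}\pi(y)^2\pi(g_2)$ in $g_2$ then gives the scalar $\nu$. Inequivalent representations are orthogonal.

Let $\Omega_0=\{\theta\in\ft:|\theta|\leq c_0h\}$, viewed also as a subset of $T$, and let $m(\mu)$ be the mean of $e^{i\ip{\mu^\flat-\mu}\theta}$ over $\Omega_0$. The function $m$ is real and tame, and $m\geq1/2$ on $U$ if $c_0$ is small. Define
$$
a_\theta=u\,b\,e^{i\ip{\mu^\flat-\mu}\theta-\ip{\mu^\flat-\mu}Y}\quad(\theta\in\Omega_0),\qquad
a'=\frac{V\psi\,u\,b\,e^{\ip{\mu^\flat+\mu}Y}}{\nu\,m}.
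$$
These functions are supported in $\Gamma$ and uniformly tame, by \eqref{eq_nu}. Put
$$
\cA_\theta=\Op\big(a_\theta\,e^{i\ip\mu\theta-\ip\mu Y}\big)\quad(\theta\in\Omega_0),\qquad
\cB_\theta=\Op\big(a'\,e^{i\ip\mu\theta-\ip\mu Y}\big)\quad(\theta\in T),
$$
and denote their kernels by $A_\theta$ and $B_\theta$. Since $\sum_wu(w\mu)=1$, the operator $\cA_\theta$ acts on the range of $\Pi_\mu$ by $b(\mu)e^{i\ip{\mu^\flat}\theta-\ip{\mu^\flat}Y}$. Consider the sesquilinear map
$$
\Phi(f,f')(g_1,g_2;\theta,\theta')=(\cA_\theta f)(g_1yg_2)\,\overline{(\cB_{\theta'}f')(g_1yg_2)} .
$$
By \eqref{eq_lassalle},
$$
\iint\Phi(f,f')\,dg_1dg_2=V\sum_{\mu\in P}\frac{\psi ub^2}m(\mu)\,e^{i\ip{\mu^\flat}\theta-i\ip\mu{\theta'}}\ip{\Pi_\mu f}{f'} .
$$
We multiply by $k(\theta'-\theta)$ and integrate, first in $\theta'\in T$ and then in $\theta\in\Omega_0$. Only $\theta'\in\Omega':=\Omega_s+\Omega_0$ contributes, and we obtain
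\begin{equation}\label{eq_factor}
V|\Omega_0|\,\ip{\cT f}{f'}=\iint_{G\times G}\iint_{\Omega_0\times\Omega'}k(\theta'-\theta)\,\Phi(f,f')\,d\theta d\theta'\,dg_1dg_2 .
\end{equation}

Let $C_q$ be the norm of
$$
\Phi:L^q(G)\times L^q(G)\longrightarrow L^1\big(G\times G;L^q(\Omega_0\times\Omega')\big).
$$
For fixed $g_1,g_2$, $\Phi$ is the product of a function of $\theta$ and a function of $\theta'$. So \eqref{eq_factor} implies
\begin{equation}\label{eq_reduction}
V|\Omega_0|\,\|\cT\|_{[p]}\leq C_{p'}\|k\|_{[p]}\leq C_1^{1-2/p}C_2^{2/p}\|k\|_{[p]},
\end{equation}
where the last step is bilinear complex interpolation \cite[Theorems 4.4.1 and 5.1.2]{BL}.

By \eqref{eq_nu} and the $W$-invariance of $\nu$, the operators $\cA_\theta$ and $\cB_{\theta'}$ act on the range of $\Pi_\mu$ by scalars of size $\lesssim(V/\nu(\mu))^{1/2}$. The Cauchy--Schwarz inequality and \eqref{eq_lassalle} give $C_2\lesssim V|\Omega_0|^{1/2}|\Omega'|^{1/2}$. The homomorphism $\theta\mapsto(\ip{\beta_j}\theta)_j$ from $T$ onto $(\bR/2\pi\bZ)^r$ preserves Haar measure, so $|\Omega'|\lesssim\sigma_1\cdots\sigma_r\lesssim L^{2r}Q|\Omega_0|$. Thus
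$$
C_2\lesssim L^rQ^{1/2}\,V|\Omega_0| .
$$
In view of \eqref{eq_reduction}, it remains to prove
\begin{equation}\label{eq_C1}
C_1\lesssim L^C\,\frac{N^n}\Delta\,V|\Omega_0| .
\end{equation}

\subsection{Localisation of the kernels}
Let $\pi_j$ be the representation of highest weight $\omega_j$, and $v_j$ a unit highest weight vector. For almost every $x\in G$, the element $xy$ is regular semisimple: its discriminant is real analytic in $x$ and non-zero at the identity. We consider only such $x$. A \emph{logarithm} of $xy$ is any $H\in\ft_\bC$ such that $\exp H$ is conjugate to $xy$. We write $t_j(H)=Y_j+\im H_j$.

\begin{lemma}\label{lem_fixed}
Let $H$ be a logarithm of $xy$. There is $c\in G$ such that, for each $j$, the vector $v=\pi_j(c)v_j$ and the number $\epsilon=\dist(v,\bC v_j)$ satisfy
$$
t_j(H)\approx h\epsilon^2,\qquad
|\pi_j(x)v-e^{i\re H_j}v|\lesssim h\epsilon,\qquad
|\ip{\pi_j(x)v}v-e^{i\re H_j}|\lesssim h\epsilon^2 .
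$$
\end{lemma}

\begin{proof}
Write $xy=z\exp(H)z^{-1}$. By the Iwasawa decomposition, $z=cz'$ where $c\in G$ and $z'$ preserves each line $\bC v_j$. Then $\pi_j(xy)v=e^{iH_j}v$.

The operator $\Theta=e^{-Y_j}\pi_j(y)$ is self-adjoint and fixes $v_j$. Its spectrum on $v_j^\perp$ lies in $[e^{-Ch},e^{-h}]$. Therefore
$$
1-|\Theta v|^2\approx h\epsilon^2,\qquad|\Theta v-v|\lesssim h\epsilon,\qquad0\leq1-\ip{\Theta v}v\lesssim h\epsilon^2 .
$$
We have $\pi_j(x)\Theta v=e^{i\re H_j-t_j}v$ with $\pi_j(x)$ unitary. Hence $e^{-t_j}=|\Theta v|$, which gives the first two estimates. The same identity gives $\ip{\pi_j(x)v}v=e^{i\re H_j+t_j}\ip{\Theta v}v$, and the third estimate follows.
\end{proof}

\begin{definition}
We say that $x$ \emph{resonates} with $\theta$ if some logarithm $H$ of $xy$ satisfies
$$
|\theta_j+\re H_j|+t_j(H)\leq L/N_j,\qquad j=1,\dots,r .
$$
\end{definition}

In that case $|H+\theta|\lesssim Lh$, and the number $\epsilon$ in Lemma \ref{lem_fixed} satisfies $h\epsilon^2\lesssim L/N_j$. In particular $\epsilon\lesssim L\ell_j$.

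\begin{lemma}\label{lem_beam}
If $x$ does not resonate with $\theta$, then $A_\theta(xy)$ and $B_\theta(xy)$ are $O(N^{-M})$ for every $M$. Moreover, uniformly in $x$,
$$
J_B(x):=\int_{\Omega'}|B_\theta(xy)|\,d\theta\lesssim L^nN^n/\Delta .
$$
\end{lemma}

\begin{proof}
Let $a$ be tame and supported in $\Gamma$, and let $-C/N\leq t_j\leq Ch$. On $\Gamma$ we have $e^{-\mu_jt_j}\lesssim e^{-N_j|t_j|/C}$. So the derivatives $\partial^I$ of $aD\prod_je^{-\mu_jt_j}$ are $\lesssim N^n\prod_jN_j^{-I_j}(1+N_j|t_j|)^{-M}$. Poisson summation gives, for real $\vartheta$,
$$
\Big|\sum_\mu a(\mu)D(\mu)\prod_je^{\mu_j(i\vartheta_j-t_j)}\Big|\lesssim_MN^n\prod_jN_j\big(1+N_j\|\vartheta_j\|+N_j|t_j|\big)^{-M}.
$$
If $H$ is a logarithm of $xy$, so is $wH$, and $0\leq t_j(wH)\lesssim h$ by Lemma \ref{lem_fixed}. Since $N_j\lesssim N$, moving $H$ by $1/N$ changes the last bound only by a constant factor. By \eqref{eq_kernel} and Lemma \ref{lem_division}, both $|A_\theta(xy)|$ and $|B_\theta(xy)|$ are
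$$
\lesssim_M\frac{N^n}{\delta_N(H)}\sum_{w\in W}\prod_jN_j\big(1+N_j\|\theta_j+\re(wH)_j\|+N_jt_j(wH)\big)^{-M}.
$$
This proves the first claim.

If $x$ resonates with some $\theta\in\Omega'$, then $-\re H$ is within $O(L/N+\sigma_1/L)$ of $\Omega_s$ for a suitable logarithm $H$. The factor of $\delta_N(H)$ indexed by $\alpha$ is then $\gtrsim s_\alpha/L$. Integrating the last display in $\theta$ gives the second claim.
\end{proof}

We shall use twice the following consequence of the Bauer--Fike theorem. If a matrix is within $\epsilon$ of a unitary matrix, their eigenvalues can be matched, with multiplicity, up to errors $O(\epsilon)$.

\begin{lemma}\label{lem_first}
If $x$ resonates with $\theta\in\Omega_0$, then $F_j=e^{i\theta_j}\pi_j(x)-1$ satisfies
\begin{equation}\label{eq_Fj}
\|F_j\|\lesssim Lh,\qquad|F_jv_j|\lesssim L^2h\ell_j .
\end{equation}
Moreover $\int_G|A_\theta(xy)|\,dx\lesssim L^C$ for every $\theta\in\Omega_0$.
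\end{lemma}

\begin{proof}
The resonant logarithm satisfies $|H|\lesssim Lh$, so the eigenvalues of $\pi_j(xy)$ are $1+O(Lh)$. The unitary matrix $\pi_j(x)$ is within $O(h)$ of $\pi_j(xy)$, and hence within $O(Lh)$ of the identity. This gives the first bound. As $\bigoplus\pi_j$ is faithful, it also shows that $x=\exp X$ with $|X|\lesssim Lh$.

Let $v$ be as in Lemma \ref{lem_fixed}. Since $1/N_j=h\ell_j^2$ and $F_j$ is normal,
$$
|F_jv|=|F_j^*v|\lesssim Lh\ell_j,\qquad|\ip{F_jv}v|\lesssim L/N_j .
$$
The vector $v_j$ is within $O(L\ell_j)$ of $\bC v$. We deduce the second bound in \eqref{eq_Fj}, and also $|\ip{F_jv_j}{v_j}|\lesssim L^3/N_j$.

Write $F_j=e^{\Xi}-1$, where $\Xi=\pi_j(X)+i\theta_j$ is skew-adjoint and small. By the spectral theorem, $|\Xi v_j|\lesssim|F_jv_j|$ and $|\ip{(F_j-\Xi)v_j}{v_j}|\leq|\Xi v_j|^2$. Thus
$$
|\Xi v_j|\lesssim L^2h\ell_j,\qquad|\ip{\Xi v_j}{v_j}|\lesssim L^4/N_j .
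$$
Decompose $X=X^0+\sum_{\alpha>0}X^\alpha$ along $\ft$ and the real root planes. The component of $\Xi v_j$ of weight $\omega_j$ is $i(X^0_j+\theta_j)v_j$. Its component of weight $\omega_j-\alpha$ has norm $\approx|X^\alpha|$ whenever $\ip{\omega_j}{\alpha^\vee}\neq0$. Therefore
$$
|X_j^0+\theta_j|\lesssim L^4/N_j,\qquad|X^\alpha|\lesssim L^2(h/N_\alpha)^{1/2}.
$$
So the set of $x$ which resonate with $\theta$ has measure $\lesssim L^C\prod_jN_j^{-1}\prod_\alpha(h/N_\alpha)$. On the other hand, by \eqref{eq_lassalle} and \eqref{eq_nu},
$$
\int_G|A_\theta(xy)|^2dx=\sum_{\mu\in P_+}b(\mu)^2e^{-2\ip{\mu^\flat}Y}D(\mu)^2\nu(\mu)\lesssim\prod_jN_j\prod_{\alpha>0}\frac{N_\alpha}h .
$$
The Cauchy--Schwarz inequality and Lemma \ref{lem_beam} give the last claim.
\end{proof}

\subsection{Averaging over a conjugacy class}
The next lemma supplies the factor $V$ in \eqref{eq_C1}.

\begin{lemma}\label{lem_class}
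Let $x_0\in G$, and let $x_1$ resonate with a point of $\Omega_0$. The set of $g\in G$ for which $gx_0g^{-1}x_1$ resonates with a point of $\Omega'$ has measure $\lesssim L^{2n}V$.
\end{lemma}

\begin{proof}
If $h=1/N$, then $V\approx1$ and there is nothing to prove. So let $h=L^{-2}\sigma_1>1/N$. We may assume that $x_0\in T$.

We first note that, for $c,c'\in G$,
\begin{equation}\label{eq_moment}
|\Ad(c)\omega_j-\Ad(c')\omega_j|\approx\dist\big(\pi_j(c)v_j,\bC\pi_j(c')v_j\big).
\end{equation}
Indeed, we may take $c'$ to be the identity. The vector $v=\pi_j(c)v_j$ satisfies $\ip{\pi_j(X)v}v=i\ip{\Ad(c)\omega_j}X$ for $X\in\fg$. Denoting its weight components by $v^\omega$, we get
$$
|\Ad(c)\omega_j-\omega_j|^2=2\sum_\omega|v^\omega|^2\ip{\omega_j-\omega}{\omega_j},
$$
and the scalar products are positive for $\omega\neq\omega_j$.

Now let $g$ be in the set under study, and put $x'=gx_0g^{-1}$ and $x_2=x'x_1$. Let $H$ be the resonant logarithm of $x_2y$. It is within $O(Lh)=O(\sigma_1/L)$ of $-\Omega_s$, and $1/N<\sigma_1/L^2$. So the $2n$ eigenvalues $e^{\pm i\ip\alpha H}$ of $\Ad(x_2y)$ are at distance $\gtrsim\sigma_1$ from $1$. By \eqref{eq_Fj}, $\Ad(x')$ is within $O(\sigma_1/L)$ of $\Ad(x_2y)$. Hence $\Ad(x_0)$ also has $2n$ eigenvalues at distance $\gtrsim\sigma_1$ from $1$. As it fixes $\ft$,
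\begin{equation}\label{eq_gap}
|\Ad(x_0)\xi-\xi|\gtrsim\sigma_1\dist(\xi,\ft),\qquad\xi\in\fg .
\end{equation}

Apply Lemma \ref{lem_fixed} to $x_2$ and $H$. The vector $v=\pi_j(c)v_j$ is within $O(L\ell_j)$ of $\bC v_j$, and $\pi_j(x_2)$ moves the line $\bC v$ by $O(Lh\ell_j)$. By \eqref{eq_Fj}, $\pi_j(x_1)$ moves this line by $O(L^2h\ell_j)$, and so the same is true of $\pi_j(x')$. By \eqref{eq_moment}, the point $\xi=\Ad(c)\omega_j$ satisfies
$$
|\xi-\omega_j|\lesssim L\ell_j,\qquad|\Ad(x')\xi-\xi|\lesssim L^2h\ell_j=\sigma_1\ell_j .
$$
Applying \eqref{eq_gap} to $\Ad(g^{-1})\xi$, we find $\dist(\Ad(g^{-1})\omega_j,\ft)\lesssim L\ell_j$. The distance from a point of $\ft$ to an adjoint orbit is attained on $\ft$. Hence $\Ad(g^{-1})\omega_j$ is within $O(L\ell_j)$ of $W\omega_j$, for every $j$. It follows that the inverses of the elements of our set lie in at most $|W|^r$ left translates of
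$$
\mathcal E=\{c\in G:\ |\Ad(c)\omega_j-\omega_j|\leq CL\ell_j\ \ \forall j\}.
$$

Finally, let $m_j=\lfloor c_1hN_j/L^2\rfloor$ with $c_1>0$ small. By \eqref{eq_moment}, the function $\prod_j\ip{\pi_j(c)v_j}{v_j}^{m_j}$ has modulus $\gtrsim1$ on $\mathcal E$. It is a diagonal coefficient, at a unit vector, of the representation of highest weight $\sum m_j\omega_j$. Schur's relations give
$$
|\mathcal E|\lesssim D\Big(\rho+\sum m_j\omega_j\Big)^{-1}\lesssim L^{2n}V .\qedhere
$$
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{thm_transfer}]
Let $J_A(x)=\int_{\Omega_0}|A_\theta(xy)|\,d\theta$. Since $A_\theta$ is a class function on $G_\bC$,
$$
(\cA_\theta f)(g_1yg_2)=\int_Gf(x)A_\theta(g_2x^{-1}g_1y)\,dx,
$$
and similarly for $\cB_\theta$. Hence
$$
C_1\leq\sup_{x,x'}\iint J_A(g_2x^{-1}g_1)J_B(g_2x'^{-1}g_1)\,dg_1dg_2
=\sup_{x_0}\iint J_A(x_1)J_B(gx_0g^{-1}x_1)\,dg\,dx_1 .
$$
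By Lemma \ref{lem_beam}, up to an error $O(N^{-M})$ we may restrict to the pairs $(x_1,g)$ considered in Lemma \ref{lem_class}. The integral in $g$ is then $\lesssim L^{3n}VN^n/\Delta$. By Lemma \ref{lem_first}, $\int J_A\lesssim L^C|\Omega_0|$. The error is harmless because $V|\Omega_0|\gtrsim N^{-n-r}$. This proves \eqref{eq_C1}, and the theorem follows.
\end{proof}

\section{Lattice points in anisotropic caps}\label{sec_count}

Here we prove Proposition \ref{prop_count}. We need one lemma about lattices and one about roots.

\subsection{Two lemmata}

\begin{lemma}\label{lem_cap}
Let $r\geq3$ and $R_1\geq\dots\geq R_r\geq1$. If $Z\subset S$ and $Z-Z\subset C\sum_j[-R_j,R_j]\beta_j$, then
$$
\#Z\lessapprox R_3\cdots R_{r-1}+\Big(\frac{R_1^3R_2\cdots R_{r-1}}N\Big)^{\frac{r-2}r},
$$
where an empty product equals $1$.
\end{lemma}

\begin{proof}
Fix $\mu_0\in Z$. If $\mu_0+v\in Z$, then $2|\ip v{\mu_0}|=|v|^2\lesssim R_1^2$. So $Z-\mu_0$ lies in a symmetric convex body $K$, namely the intersection of the box with a slab of width $O(R_1^2/N)$. Every hyperplane section of the box has area $\lesssim R_1\cdots R_{r-1}$. Hence $\vol K\lesssim R_1^3R_2\cdots R_{r-1}/N$.

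Consider the lattice dual to $P$, with the norm $\xi\mapsto\sup_{v\in K}|\ip\xi v|$. Let $w_1\leq\dots\leq w_r$ be its successive minima, attained at independent vectors $\xi_1,\dots,\xi_r$. Minkowski's second theorem and Mahler's inequality $\vol K\cdot\vol K^\circ\gtrsim1$ give $w_1\cdots w_r\lesssim\vol K$. A fixed multiple of the basis dual to $(\beta_j)$ lies in the dual lattice, so we also have $w_l\lesssim R_{r+1-l}$.

For $\mu\in Z$, the numbers $\ip{\xi_l}{\mu-\mu_0}$ are integers in $[-w_l,w_l]$. Fixing the first $r-2$ of them confines $\mu$ to a plane. By Lemma \ref{lem_plane},
$$
\#Z\lessapprox\prod_{l\leq r-2}(1+w_l).
$$
If $w_1\leq1$, this is $\lesssim R_3\cdots R_{r-1}$. Otherwise it is $\lesssim w_1\cdots w_{r-2}\lesssim(\vol K)^{(r-2)/r}$.
\end{proof}

Let $n_j$ be the number of positive roots in the span of $\beta_1,\dots,\beta_j$. Thus $n_0=0$, $n_1=1$ and $n_r=n$.

\begin{lemma}\label{lem_roots}
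For $0\leq j\leq r$ we have $n-n_j\geq(r-j)(r+j+1)/2$. In particular $n\geq r(r+1)/2$.
\end{lemma}

\begin{proof}
The span is generated by $j$ elements of some base of the root system \cite[VI, \S1.7]{Bbk}. Since $\fg$ is simple, the Dynkin diagram of this base is a tree. Each of the $r(r+1)/2$ unordered pairs of nodes, possibly equal, is joined by a path. The sum of the simple roots along this path is a root \cite[VI, \S1.6]{Bbk}. At most $j(j+1)/2$ of these roots lie in the span.
\end{proof}

\subsection{Proof of Proposition \ref{prop_count}}
Set $\sigma_{r+1}=1$ and $x_j=\sigma_j/\sigma_{j+1}\leq1$. A positive root outside the span of $\beta_1,\dots,\beta_{j-1}$ has $s_\alpha\geq\sigma_j=x_j\cdots x_r$. Hence
\begin{equation}\label{eq_monomials}
\Delta\geq\prod_jx_j^{n_j},\qquad Q=\prod_jx_j^{j-r},\qquad
\sigma_1\cdots\sigma_r=\prod_jx_j^j,\qquad\sigma_1\sigma_2=x_1\prod_{j\geq2}x_j^2 .
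\end{equation}

The points of $P$ in a translate of $\cR$ lie on $\lesssim(\sigma_3\cdots\sigma_r)^{-1}$ planes parallel to $\beta_1$ and $\beta_2$. By Lemma \ref{lem_plane}, every $Z\subset S$ satisfies
\begin{equation}\label{eq_L0}
\Lambda(Z)\lessapprox\sigma_1\sigma_2 .
\end{equation}
With \eqref{eq_monomials}, this gives $\Lambda^{n/2}\lessapprox x_1^{n/2-1}\Delta$. We have $n\geq3$, and $n\geq6$ if $r\geq3$. So \eqref{eq_c2} holds if $\kappa=1$, and also if $r\geq3$ and $\kappa\geq x_1$. This covers all the choices of $\kappa$ below.

\medskip
\noindent\textbf{Case 1: $r=2$ or $N\sigma_1^2\leq\sigma_2$.} We take $Z=S$ and $\kappa=1$, so that \eqref{eq_c1} holds. Here $N^{r-2}\leq(\sigma_2/\sigma_1^2)^{r-2}$. By \eqref{eq_monomials} and \eqref{eq_L0},
$$
\Delta^{-1}N^{r-2}\Lambda^{\frac{n+r-2}2}\lessapprox x_1^{\frac{n-3r+4}2}\prod_{j\geq2}x_j^{n-n_j}\leq1,
$$
because $n-3r+4\geq(r^2-5r+8)/2>0$. This proves \eqref{eq_c3}.

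\medskip
\noindent\textbf{Case 2: $r\geq3$ and $N\sigma_1^2>\sigma_2$.} Let $\tau(\mu)=\ip\mu{\beta_1}/(|\beta_1|N)\in[-1,1]$. We split $S$ into the set $\{|\tau|\leq x_1\}$, for which we take $\kappa=x_1$, and the sets $\{\kappa/2<\pm\tau\leq\kappa\}$, where $\kappa$ runs over the powers of $2$ in $(x_1,1]$. Since $\sigma_1^{-1}<x_1N$, the bound \eqref{eq_c1} holds.

Let $Z$ be one of these sets, and let $\mu,\mu'\in Z$ lie in the same translate of $\cR$. Then $\mu'-\mu=t\beta_1+v$ with $|t|\leq2/\sigma_1$ and $v\in\sum_{j\geq2}[-2/\sigma_j,2/\sigma_j]\beta_j$. We claim that $|t|\lesssim(\kappa\sigma_2)^{-1}$. This is clear if $\kappa=x_1$. Otherwise it follows from
$$
0=\ip{\mu'-\mu}{\mu'+\mu}=t\ip{\beta_1}{\mu'+\mu}+O(N/\sigma_2),\qquad|\ip{\beta_1}{\mu'+\mu}|\gtrsim\kappa N .
$$
We may therefore apply Lemma \ref{lem_cap} with $R_1=(\kappa\sigma_2)^{-1}$ and $R_j=\sigma_j^{-1}$ for $j\geq2$. We obtain $\Lambda\lessapprox\max(\Lambda_1,\Lambda_2)$, where
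$$
\Lambda_1=\sigma_1\sigma_2\sigma_r,\qquad
\Lambda_2^r=(\sigma_1\cdots\sigma_r)^2\Big(\frac{\sigma_1\sigma_r}{N\kappa^3\sigma_2^3}\Big)^{r-2}.
$$

Suppose first that $\Lambda_1\geq\Lambda_2$. Then \eqref{eq_monomials} gives $\Delta^{-1}Q^{\frac{r-1}4}\Lambda^{\frac{n-1}2}\lessapprox\prod x_j^{e_j}$, where by Lemma \ref{lem_roots}
\begin{align*}
e_1&=\tfrac{n-1}2-1-\tfrac{(r-1)^2}4\geq\tfrac{3r-7}4,\\
e_j&=n-1-n_j-\tfrac{(r-j)(r-1)}4\geq\tfrac{(r-j)(r+2j+3)}4-1\qquad(2\leq j<r),\\
e_r&=\tfrac{3(n-1)}2-n=\tfrac{n-3}2 .
\end{align*}
All these exponents are positive, so \eqref{eq_c3} holds.

Suppose now that $\Lambda_2>\Lambda_1$. As $n\geq r+2$, we can combine this bound with \eqref{eq_L0} to get
$$
\Lambda^{\frac{n+r-2}2}\lessapprox\Lambda_2^r\,(\sigma_1\sigma_2)^{\frac{n-r-2}2}.
$$
After multiplication by $\kappa N^{r-2}$, the powers of $N$ cancel and the power of $\kappa$ is $\kappa^{7-3r}\leq x_1^{7-3r}$. Hence $\Delta^{-1}\kappa N^{r-2}\Lambda^{\frac{n+r-2}2}\lessapprox\prod x_j^{e'_j}$, where
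\begin{align*}
e'_1&=(7-3r)-1+2+(r-2)+\tfrac{n-r-2}2=\tfrac{n-5r+10}2\geq\tfrac{(r-4)(r-5)}4,\\
e'_j&=-n_j+2j-2(r-2)+(n-r-2)\geq\tfrac{(r-1-j)(r+j-4)}2\qquad(2\leq j<r),\\
e'_r&=-n+2r-(r-2)+(n-r-2)=0 .
\end{align*}
Since $r\geq3$ is an integer, all these exponents are non-negative. This proves \eqref{eq_c3} and completes the proof of Proposition \ref{prop_count}.\qed

\appendix

\section{Removing the loss in rank at least five}\label{sec_eps}

This appendix proves Part (3) of Theorems \ref{thm_main} and \ref{thm_class}. We isolate the major arcs, in the spirit of \cite{Bo,Z2}.

\begin{proposition}\label{prop_major}
Let $r\geq5$. There are $\eta>0$ and a decomposition $E_N=E'+E''$ such that
$$
\|E''\|_{[\infty]}\lesssim N^{d-2-\eta/2},\qquad
\|E'\|_{[p]}\lesssim N^{d-2-2d/p}\quad\text{for }p>\tfrac{2d}{d-2},
$$
and $\|E'\|_{[p]}\lesssim\log N$ for $p=\frac{2d}{d-2}$.
\end{proposition}

Granting this, Part (1) of Theorem \ref{thm_main} gives $\|E''\|_{[p_c]}\lessapprox N^{d-2-2d/p_c}$. Interpolating with the power saving at $p=\infty$, we get $\|E''\|_{[p]}\lesssim N^{d-2-2d/p}$ for $p>p_c$. This proves Part (3). For Theorem \ref{thm_class}, we compose the three operators with averaging over conjugations, which is a contraction on every $L^p$, and use $\frac{2d}{d-2}$ in place of $p_c$.

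\begin{proof}[Proof of Proposition \ref{prop_major}]
Let $\psi_0(\mu)=\zeta((|\mu|^2-|\rho|^2)/N^2)$ and
$$
U(t)=e^{it(\cL+|\rho|^2)}\zeta(\cL/N^2)=|W|^{-1}\Op\big(\psi_0e^{it|\mu|^2}\big).
$$
Then $E_N=\frac1{2\pi}\int_0^{2\pi}e^{-itN^2}U(t)\,dt$. We use two known bounds:
\begin{align}
\|U(t)\|_{[\infty]}&\lesssim\min(N^d,|t|^{-d/2}),&&|t|\leq c/N,\label{eq_BGT}\\
\|U(2\pi a/q+t)\|_{[\infty]}&\lesssim N^dq^{-r/2}(1+N^2|t|)^{-r/2},&&|t|\leq2\pi/(qN),\label{eq_Weyl}
\end{align}
where $c>0$ is small, $(a,q)=1$ and $q\leq N$. The first is \cite[Lemma 2.5]{BGT}. The second is the kernel bound of \cite{Z1}. It also follows from \eqref{eq_kernel} and Lemma \ref{lem_division} by the standard estimate for smoothly weighted quadratic Weyl sums.

Let $t_0=N^{\eta-2}$ with $\eta$ small. On $\bR/2\pi\bZ$, the cut-offs $\zeta((t-2\pi a/q)/t_0)$ with $q\leq N^\eta$ and $(a,q)=1$ have disjoint supports. Consider the part of the integral for $E_N$ which they leave over. By Dirichlet's theorem and \eqref{eq_Weyl}, its norm $\|\cdot\|_{[\infty]}$ is
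$$
\lesssim N^{d-2}\Big(\sum_{q>N^\eta}q^{1-r/2}+N^{-\eta(r/2-1)}\Big)\lesssim N^{d-2-\eta/2}.
$$
We put this part in $E''$.

On the arc around $2\pi a/q$, we expand a periodic function on $P$:
$$
e^{2\pi ia|\mu|^2/q}=\sum_{\theta\in T,\ q\theta=0}\cG(a,q,\theta)\,e^{i\ip\mu\theta}.
$$
The coefficients are normalised Gauss sums of a fixed non-degenerate form, so $|\cG|\lesssim q^{-r/2}$. Thus $U(2\pi a/q+t)=\sum_\theta\cG(a,q,\theta)U_\theta(t)$, where
$$
U_\theta(t)=|W|^{-1}\Op\big(\psi_0e^{it|\mu|^2+i\ip\mu\theta}\big),\qquad|t|\leq2t_0 .
$$

Suppose that $\exp\theta$ is not central. Then $|\sin(\ip\alpha\theta/2)|\gtrsim1/q$ for some root $\alpha$. For $|\im H|\leq1/N$, the exponential sum in \eqref{eq_kernel} associated with $U_\theta(t)$ is
$$
\lesssim_MN^{n+r}\big(1+N^{1-\eta}\|\theta+\re H\|\big)^{-M}.
$$
It is negligible unless $\|\theta+\re H\|\leq N^{-1/2}$, and in that case $\delta_N(H)\gtrsim q^{-1}N^{1-n}$. Lemma \ref{lem_division} gives $\|U_\theta(t)\|_{[\infty]}\lesssim qN^{d-1}$. The total contribution of these terms is
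$$
\lesssim t_0N^{d-1}\sum_{q\leq N^\eta}q^{r+2}\lesssim N^{d-3+(r+4)\eta}.
$$
For small $\eta$ we may put it in $E''$ as well.

Let $E'$ be the contribution of the boundedly many $\theta$ with $\exp\theta$ central. For these, $U_\theta(t)$ is $U(t)$ composed with a translation and a unimodular constant. Interpolating \eqref{eq_BGT} with $\|U(t)\|_{[2]}\leq1$, we obtain
$$
\|E'\|_{[p]}\lesssim\sum_qq^{1-r/2}\int_{|t|\leq2t_0}\min(N^d,|t|^{-d/2})^{1-2/p}\,dt .
$$
The series converges because $r\geq5$. The integral is $\lesssim N^{d-2-2d/p}$ if $p>\frac{2d}{d-2}$, and $\lesssim\log N$ if $p=\frac{2d}{d-2}$.
\end{proof}

\end{document}
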